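\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\C{\mathbb C}
\def\g{\mathfrak g}
\def\a{\mathfrak a}
\def\ra{\rightarrow}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calS}{\mathcal S}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Sie}{\mathfrak S}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

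\title[The Harish-Chandra Schwartz space of an automorphic quotient]{On the spectral decomposition of the automorphic Harish-Chandra Schwartz space: Lapid's conjecture for quasi-split classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Langlands's spectral decomposition of $L^2(G(F)\backslash G(\A))$ restricts to a topological isomorphism of Schwartz spaces, if $G$ is a quasi-split symplectic, special orthogonal or unitary group over a number field. This was conjectured by Lapid. The result covers the entire spectrum, including the Eisenstein series attached to residual and to non-generic data. It yields bounds for all unitary Eisenstein series which are polynomial in all archimedean parameters. Our main tool is a localization theorem for wave packets. For an arbitrary reductive group, it reduces the conjecture to two hypotheses, one on residual exponents and one on intertwining operators.
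\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\subsection*{Context}

Let $G$ be a connected reductive group over a number field $F$ and put $[G]=G(F)A_G^\R\backslash G(\A)$. Grobner and \v Zunar \cite{GZ} showed that the decompositions of the space of automorphic forms along the parabolic and the cuspidal support hold topologically, once $K_\infty$-finiteness is abandoned. Their paper ends with the question whether the formation of Eisenstein series is continuous and surjective in the smooth setting.

They work with a fixed ideal of finite codimension in $\calZ(\g)$. For period integrals and relative trace formulas one has to ask the same question for all infinitesimal characters at once. The appropriate space is then the {\it Harish-Chandra Schwartz space} $\calC([G])$, and the expected answer is a conjecture of Lapid \cite{La13}: Langlands's isometry should identify $\calC([G])$ with the space of Schwartz functions of the spectral parameter which satisfy the functional equations. This is the automorphic counterpart of the description of the Schwartz algebra of a reductive group over a local field.

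Franke proved that a wave packet with one $K_\infty$-finite inducing vector and a smooth compactly supported amplitude lies in $\calC([G])$, cf.\ \cite{Fr}, \S5.3, and \cite{De}. Lapid established a cuspidal version of his conjecture under hypotheses which hold for $\GL_n$. Chaudouard \cite{Ch} and Boisseau \cite{Bo} obtained uniform bounds for residual Eisenstein series on $\GL_n$, where the residual spectrum is known explicitly. For quasi-split classical groups, Finis and Lapid \cite{FL} bounded the logarithmic derivatives of the global normalizing factors on average. To our knowledge, even the cuspidal version of the conjecture has remained open for classical groups of general rank.

\subsection*{Results}
For a standard parabolic subgroup $P=L_PN_P$, let $\calH_P$ be the representation induced from the whole discrete spectrum of $L_P$. Let $\calS_P$ be the space of Schwartz functions on $i\check\a_P$ with values in its smooth vectors. Our main result is the following

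\begin{thm*}
Let $G$ be a quasi-split symplectic, special orthogonal or unitary group over a number field. Then
$$(\phi_P)_P\longmapsto \sum_P \frac1{n_P}\int_{i\check\a_P}E_P(\phi_P(\lambda),\lambda)\,d\lambda$$
is a bi-continuous isomorphism of $G(\A)$-representations
$$\Big\{(\phi_P)\in\bigoplus_P\calS_P \ \Big|\ \phi_{P'}(w\lambda)=M(w,\lambda)\phi_P(\lambda)\ \text{ for all } w\in W(P,P')\Big\}\ \stackrel{\sim}{\longrightarrow}\ \calC([G]).$$
Moreover, fix a level and a differential operator $\partial$ on $i\check\a_P$ of order $m$ with constant coefficients. Then there is a $d$ such that
$$|\partial E_P(\varphi,\lambda)(g)|\ll e^{\rho_0(H_0(g))}\,(1+|H_0(g)|)^m\,(1+|\lambda|)^{d}\,\|\calD^d\varphi\|$$
for all $g$ in a Siegel set, all $\lambda\in i\check\a_P$ and all automorphic forms $\varphi\in\calH_P$ of that level. Here $\calD$ is a Laplace operator on $G_\infty$.
\end{thm*}

We refer to Thm.\ \ref{thm:classical} for the proof. It rests on a criterion for general reductive groups, Thm.\ \ref{thm:general}: if the exponents of square-integrable automorphic forms approach the unitary axis at most polynomially fast, then the conjecture holds if and only if the operators $M(w,\lambda)$ preserve Schwartz functions.

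The key to this criterion is Thm.\ \ref{thm:loc}. It says that the wave packet with amplitude $e^{-\lambda(x)}\phi(\lambda)$ is concentrated where $H_0(g)$ is close to the dominant conjugate of $x$, uniformly in $x$. To prove it, we compute the wave packet in this region by induction. The mass found there exhausts its $L^2$-norm, which is known from Langlands's theorem, so almost nothing is left elsewhere. We need neither Maass--Selberg relations nor a construction of the residual spectrum. The pointwise bounds for Eisenstein series come out at the end.

Several ingredients are borrowed. The mean square bound \eqref{eq:bessel} is an instance of Bernstein's method \cite{Be}. Exponential polynomials are used as in \cite{La11} and \cite{De}. The comparison of a space with its boundary degenerations is modelled on the local scattering theory of \cite{SV} and \cite{DHS}. Our treatment of intertwining operators follows the pattern of \cite{MS}, \cite{La13} and \cite{FL}.

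For classical groups we use the endoscopic classification of Arthur \cite{Ar13} and Mok \cite{Mok}. Its remaining inputs have been supplied in \cite{AGIKMS} and in the recent preprint \cite{HD}. The general criterion does not depend on it. We do not verify the two hypotheses for exceptional or non-quasi-split groups.

\section{Notation and basic assumptions}

\subsection{Groups}
Until \S\ref{sect:classical}, $G$ is any connected reductive group over $F$. We fix a minimal parabolic $F$-subgroup $P_0=L_0N_0$ and a maximal compact subgroup $K_\infty K_{\A_f}$ of $G(\A)$ in good position. All parabolic subgroups are standard. All functions are invariant under $A_G^\R$. Accordingly, $\a_P$ denotes the Lie algebra of $A_P^\R\cap G(\A)^1$, $\check\a_P$ its dual, and $H_P:G(\A)\ra\a_P$ the height function. We abbreviate $P_0$ by $0$ in subscripts, and $\rho_P$ has its usual meaning.

The Killing form of $\g={\rm Lie}(G_\infty)$ gives an inner product $x\cdot y$ on $\a_0$. For $P\subseteq Q$ we have the orthogonal decomposition $\a_P=\a_Q\oplus\a_P^Q$. We put $\<x\>=1+|x|$.

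Let $\Delta^Q$ be the set of simple roots and $W^Q$ the Weyl group of $L_Q$. We write $W^Q(P,P')$ for the set of $w\in W^Q$ of minimal length in $wW^P$ with $wL_Pw^{-1}=L_{P'}$. For $x\in\a_0$, let $[x]_Q$ be its $\Delta^Q$-dominant conjugate under $W^Q$. If $x\in\a_P$, then $[x]_Q=wx$ for some $P'\subseteq Q$ and $w\in W^Q(P,P')$. We omit the superscript $Q=G$ and put $n_P=\sum_{P'}|W(P,P')|$.

We fix an open subgroup $K$ of $K_{\A_f}$. Unless stated otherwise, all functions are right-$K$-invariant, and all constants may depend on $G$ and $K$. Let $\calD=1-\Omega_G+2\Omega_{K_\infty}$ be the usual elliptic element of $\mathcal U(\g)$. Here the Casimir elements are taken with respect to an extension of the Killing form of $[\g,\g]$.

\subsection{Reduction theory}
Put $X_Q=A_G^\R L_Q(F)N_Q(\A)\backslash G(\A)$, so that $X_G=[G]$. These spaces carry the quotient measures for which $N_Q(F)\backslash N_Q(\A)$ has volume one. For a large constant $c_0$ and $Z\subseteq\a_0$ let
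$$\Sie^Q=\{g\in G(\A)\ |\ \alpha(H_0(g))\geq -c_0 \text{ for all }\alpha\in\Delta^Q\},\qquad \Sie^Q(Z)=\Sie^Q\cap H_0^{-1}(Z).$$
These sets are left-$N_0(\A)$-invariant. Let $X_Q(Z)$ be the image of $\Sie^Q(Z)$ in $X_Q$. For a function $f$ on $G(\A)$ we write
$$f^\natural(g)=e^{-\rho_0(H_0(g))}f(g).$$
For $\alpha\in\Delta^Q$, let $R_\alpha\subset Q$ be the parabolic subgroup with $\Delta^{R_\alpha}=\Delta^Q\setminus\{\alpha\}$. Fix a compact neighbourhood $\omega$ of $K$ in $G(\A)$. We use four standard facts, cf.\ \cite{Fr}, \S2.1--2.2, \cite{MW95}, I.2.1 and I.2.10, and \cite{Be}, \S3.

\begin{enumerate}
\item[(R1)] $G(\A)=Q(F)\Sie^Q$. If $\gamma\in Q(F)$ and $g,\gamma g\in\Sie^Q\omega$, then $H_0(\gamma g)-H_0(g)$ is bounded. If moreover $\alpha(H_0(g))$ is large enough, then $\gamma\in R_\alpha(F)$.
\item[(R2)] If $f$ is left-$P_0(F)N_Q(\A)$-invariant and $|f^\natural|\leq m\circ H_0$ on $\Sie^Q(Z)$, then the $L^2$-norm of $f$ on $A_G^\R P_0(F)N_Q(\A)\backslash\Sie^Q(Z)$ is $\ll\|m\|_{L^2(Z)}$.
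\item[(R3)] For $u\in\mathcal U(\g)$ there is a $d$ such that $|(uf)^\natural(g)|\ll\sum_{j\leq d}\|\calD^jf\|_{L^2(g\omega)}$ for all $f\in C^\infty(X_Q)$ and $g\in\Sie^Q$. Here $g\omega$ is viewed as a subset of $X_Q$.
\item[(R4)] There are finitely many $u_i\in\mathcal U(\g)$ such that the constant term of any $f\in C^\infty(X_Q)$ along $R=R_\alpha$ satisfies
$$|(f-f_R)^\natural(g)|\ll e^{-\alpha(H_0(g))}\sum_i\sup_{\Sie^Q}|(u_if)^\natural|,\qquad g\in\Sie^Q.$$
\end{enumerate}

\subsection{Langlands's theorem}
Let $\calH_P$ be the Hilbert space of $K$-fixed vectors in the representation unitarily induced from $L^2_{dis}([L_P])$. We realize it in functions on $X_P$ which transform under $A_P^\R$ by $e^{\rho_P}$. Decompose $L^2_{dis}([L_P])$ into irreducible summands $\sigma$. Then $\calH_P$ is the Hilbert sum of finite-dimensional spaces $V_{\sigma,\kappa}$ of automorphic forms, where $\kappa$ denotes the $K_\infty$-type. On $V_{\sigma,\kappa}$ the operator $\calD$ is a scalar $\Lambda\geq1$.

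Let $\calB_P$ be a union of orthonormal bases of these spaces, and write $\Lambda_\varphi$ for the eigenvalue of $\varphi\in\calB_P$. For $\lambda\in i\check\a_P$, the eigenvalue of $\calD$ on $e^{\lambda\circ H_P}\varphi$ is $\Lambda_\varphi+|\lambda|^2$. The infinitesimal character and the $K_\infty$-type of this function are bounded by a polynomial in the eigenvalue. Indeed, every $u\in\mathcal U(\g)$ is dominated by a power of $\calD$, uniformly in all unitary representations.

Put $\calL_P=L^2(i\check\a_P,\calH_P)$. We let $\calD$ act on it by the eigenvalues above, set $\|\phi\|_d=\|\calD^d\phi\|$, and write $\calL_P^\infty$ for the space on which all these norms are finite. For $x\in\a_P$ and $w\in W(P,P')$ we have unitary operators
$$(T_x\phi)(\lambda)=e^{-\lambda(x)}\phi(\lambda),\qquad (S_w\phi)(w\lambda)=M(w,\lambda)\phi(\lambda).$$
They commute with $\calD$, and $S_wT_x=T_{wx}S_w$.

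For $P\subseteq Q$, let $E_P^Q(\varphi,\lambda)$ be the Eisenstein series on $X_Q$, defined by summation over $P(F)\backslash Q(F)$. For $\phi$ in the dense subspace $\calL_P^0=C_c^\infty(i\check\a_P)\otimes{\rm span}\,\calB_P$ of $\calL_P^\infty$, put
$$\Theta_P^Q\phi=\int_{i\check\a_P}E^Q_P(\phi(\lambda),\lambda)\,d\lambda.$$
We apply Langlands's theorem to $L_Q$, cf.\ \cite{Ar05}, Thm.\ 7.2, or \cite{MW95}, VI.2. With the usual measures, it says that $\Theta^Q_P$ extends to a bounded equivariant operator $\calL_P\ra L^2(X_Q)$, and that
\begin{gather}
\Theta^Q_{P'}S_w=\Theta_P^Q\quad(w\in W^Q(P,P')),\qquad (\Theta^Q_{P'})^*\Theta^Q_P=\sum_{w\in W^Q(P,P')}S_w,\label{eq:L1}\\
\sum_Pn_P^{-1}\,\Theta_P\Theta_P^*={\rm id}_{L^2([G])}.\label{eq:L2}
\end{gather}
By (R3) there is a $d_0$ with
\begin{equation}\label{eq:trivial}
|(\Theta_P^Q\phi)^\natural(g)|\ll\|\phi\|_{d_0},\qquad\phi\in\calL_P^\infty,\ g\in\Sie^Q.
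\end{equation}
The same holds for each derivative of $\Theta_P^Q\phi$, with a larger $d_0$.

\subsection{Schwartz spaces and two hypotheses}
The Fr\'echet space $\calC([G])^K$ consists of the smooth functions on $[G]/K$ for which the seminorms
$$\sup_{g\in\Sie^G}|(uf)^\natural(g)|\,\<H_0(g)\>^k,\qquad u\in\mathcal U(\g),\ k\in\N,$$
are finite. The Harish-Chandra Schwartz space is the LF-space $\calC([G])=\varinjlim_K\calC([G])^K$.

Let $\calS_P\subset\calL_P^\infty$ be the Fr\'echet space of Schwartz functions with values in $\calH_P^\infty$. Writing $\check\phi(y)=\int e^{\lambda(y)}\phi(\lambda)\,d\lambda$ for $y\in\a_P$, its topology is given by the $L^2$-norms of $\<y\>^k(\calD^d\phi)\check{\ }(y)$. The operator $T_x$ translates $\check\phi$ by $x$. The letter $\nu$ will denote a continuous seminorm on $\calS_P$, which may change from line to line.

We consider the following hypotheses. Exponents are normalized by the usual $\rho$-shift.

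\begin{enumerate}
\item[(A)] There is an $N$ with the following property. Let $P'\subseteq P$, let $\varphi\in\calB_P$, and let $\mu$ be an exponent of the constant term $\varphi_{P'}$. Then $\re\mu(y)\leq-(2\Lambda_\varphi)^{-N}|y|$ for all $\Delta^P$-dominant $y\in\a_{P'}^P$.
\item[(B)] For all $w\in W(P,P')$, the operator $S_w$ maps $\calS_P$ continuously to $\calS_{P'}$.
\end{enumerate}

Hypothesis (A) is a uniform version of Langlands's criterion for square-integrability, \cite{MW95}, I.4.11.

\section{Wave packets near the cusps}

\subsection{Exponential polynomials}

\begin{lem}\label{lem:exp}
Let $n,k\in\N$ and $B\geq2$. Let $\xi$ be a solution of $\prod_{j=1}^n(\frac d{dt}-z_j)\xi=0$, where $|z_j|\leq B$. Suppose that $\xi=\xi^0+\xi^-$, where the exponents of $\xi^0$ are purely imaginary and those of $\xi^-$ have real part at most $-1/B$. Then
$$|\xi^-(t)|\ll B^{O(1)}\<t\>^{-k}\|\xi\|_{L^2[0,1]},\qquad t\geq0,$$
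with constants depending only on $n$ and $k$.
\end{lem}

\begin{proof}
The function $\xi(t/B)$ solves an equation whose roots lie in the closed unit disc. These equations form a compact family, so the initial values of their solutions are uniformly bounded by the norm in $L^2[0,1]$. Hence $|\xi^{(m)}(0)|\ll_m B^{m+1/2}\|\xi\|_{L^2[0,1]}$.

Let $p_0$ and $p_-$ be the minimal polynomials of $d/dt$ on $\xi^0$ and $\xi^-$. Their resultant has absolute value at least $B^{-n^2}$. By Cramer's rule, $ap_0+bp_-=1$ with polynomials $a,b$ of degree at most $n$ and coefficients of size $B^{O(1)}$. Since $\xi^-=(ap_0)(d/dt)\xi$, the first $n$ derivatives of $\xi^-$ at $0$ are $\ll B^{O(1)}\|\xi\|_{L^2[0,1]}$.

Number the $z_j$ so that $z_1,\dots,z_l$ are the roots of $p_-$. Newton's interpolation formula gives
$$\xi^-(t)=\sum_{m<l}e_m(t)\,\Big(\prod_{j\leq m}\big(\tfrac d{dt}-z_j\big)\xi^-\Big)(0),$$
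where $e_m(t)$ is the divided difference of $z\mapsto e^{tz}$ at $z_1,\dots,z_{m+1}$. By the Hermite--Genocchi formula, $|e_m(t)|\leq t^me^{-t/B}\ll B^{m+k}\<t\>^{-k}$.
\end{proof}

\subsection{Uniform approximation by the weak constant term}
Let $P\subseteq Q$, $\alpha\in\Delta^Q$ and $R=R_\alpha$. Let $\mathcal W$ be the set of pairs $(P',w)$ such that $P'\subseteq R$, $w\in W^Q(P,P')$, and $w$ has minimal length in $W^Rw$. Put
$$\Theta_P^{Q,R}=\sum_{(P',w)\in\mathcal W}\Theta^R_{P'}S_w.$$
We denote by $Y_\alpha$ the element of $\a_R^Q$ with $\alpha(Y_\alpha)=1$.

\begin{prop}\label{prop:asym}
Assume {\rm (A)}. For every $k$ there is a $d$ such that
$$|(\Theta_P^Q\phi-\Theta_P^{Q,R}\phi)^\natural(g)|\ll\<\alpha(H_0(g))\>^{-k}\,\|\phi\|_d,\qquad\phi\in\calL_P^\infty,\ g\in\Sie^Q.$$
\end{prop}

\begin{proof}
As $\Sie^Q\subseteq\Sie^R$, both terms satisfy \eqref{eq:trivial}. So we may assume that $\phi\in\calL_P^0$ and that $t:=\alpha(H_0(g))\geq0$. By (R4) we may replace $\Theta_P^Q\phi$ by its constant term along $R$.

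This constant term again satisfies \eqref{eq:trivial}, because $\Sie^Q$ is $N_R(\A)$-invariant. By duality in $\calL_P$ we obtain
\begin{equation}\label{eq:bessel}
\sum_{\varphi\in\calB_P}\int_{i\check\a_P}\big|(E_P^Q(\varphi,\lambda)_R)^\natural(h)\big|^2\,(\Lambda_\varphi+|\lambda|^2)^{-2d_0}\,d\lambda\ll1,\qquad h\in\Sie^Q.
\end{equation}
Write $g=\exp(tY_\alpha)g_0$. Then $\exp(rY_\alpha)g_0\in\Sie^Q$ for all $r\geq0$. Put
$$\xi_{\varphi,\lambda}(r)=(E_P^Q(\varphi,\lambda)_R)^\natural(\exp(rY_\alpha)g_0).$$
The element $Y_\alpha\in\calZ(\mathfrak l_R)$ is integral over the image of $\calZ(\g)$ under the Harish-Chandra homomorphism. Hence $\xi_{\varphi,\lambda}$ satisfies a monic differential equation with constant coefficients. Its order is fixed, and its roots are bounded by a polynomial in $\Lambda_\varphi+|\lambda|^2$.

For almost all $\lambda\in i\check\a_P$ we have, cf.\ \cite{BL}, \S6, or \cite{La11}, Prop.\ 4,
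$$E_P^Q(\varphi,\lambda)_R=\sum_wE^R_{R_w}(M(w,\lambda)\varphi_{P_w},w\lambda).$$
Here $w$ runs through the representatives of minimal length of $W^R\backslash W^Q/W^P$. The groups $P_w\subseteq P$ and $R_w\subseteq R$ have the Levi subgroups $L_P\cap w^{-1}L_Rw$ and $L_R\cap wL_Pw^{-1}$. The term of index $w$ contributes to $\xi_{\varphi,\lambda}$ exponents of the form $(\lambda+\mu)(w^{-1}Y_\alpha)$, where $\mu$ is an exponent of $\varphi_{P_w}$.

The terms with $P_w=P$ are those indexed by $\mathcal W$, and their exponents are imaginary. Now let $P_w\neq P$. For $\beta\in\Delta^P$ the root $w\beta$ is positive, and for at least one such $\beta$ it is not a root of $L_R$. So the projection of $w^{-1}Y_\alpha\in\a_{P_w}$ to $\a^P_{P_w}$ is dominant and non-zero. By (A), the exponents of this term have real part at most $-(2\Lambda_\varphi)^{-N'}$, for a fixed $N'$.

Thus Lem.\ \ref{lem:exp} applies, with $B$ a fixed power of $2(\Lambda_\varphi+|\lambda|^2)$. Write $\phi=\sum_\varphi\phi_\varphi\,\varphi$. For some $d_1$ depending on $k$, the quantity to be estimated is
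$$\Big|\sum_\varphi\int\phi_\varphi(\lambda)\,\xi^-_{\varphi,\lambda}(t)\,d\lambda\Big|\ll\<t\>^{-k}\sum_\varphi\int|\phi_\varphi(\lambda)|\,(\Lambda_\varphi+|\lambda|^2)^{d_1}\,\|\xi_{\varphi,\lambda}\|_{L^2[0,1]}\,d\lambda.$$
We apply the Cauchy--Schwarz inequality, and integrate \eqref{eq:bessel} at $h=\exp(rY_\alpha)g_0$ over $0\leq r\leq1$. This bounds the right-hand side by a constant times $\<t\>^{-k}\|\phi\|_{d_0+d_1}$.
\end{proof}

Since $\|T_x\phi\|_d=\|\phi\|_d$, this estimate is uniform in all translates of $\phi$.

\section{Localization of wave packets}

\begin{thm}\label{thm:loc}
Assume {\rm (A)} and {\rm (B)}. For all $P\subseteq Q$ and $k\in\N$ there is a continuous seminorm $\nu$ on $\calS_P$ such that
\begin{equation}\label{eq:loc}
|(\Theta_P^QT_x\phi)^\natural(g)|\leq\nu(\phi)\,\big\<H_0(g)-[x]_Q\big\>^{-k}
\end{equation}
for all $\phi\in\calS_P$, $x\in\a_P$ and $g\in\Sie^Q$.
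\end{thm}

\begin{proof}
We argue by induction on $Q$, so we assume the theorem for all parabolic subgroups properly contained in $Q$.

\medskip\noindent{\it Step 1: The case $x=0$.} For $\mu\in i\check\a_Q$ we have $E_P^Q(\varphi,\lambda+\mu)=e^{\mu\circ H_Q}E_P^Q(\varphi,\lambda)$. So $\Theta_P^Q$ turns multiplication of $\check\phi$ by a unitary character $m$ of $\a_Q$ into multiplication by $m\circ H_Q$. The same then holds for all bounded Borel functions $m$ on $\a_Q$. It follows that $\|\<H_Q\>^k\calD^j\Theta_P^Q\phi\|\leq\nu(\phi)$, and (R3) gives
$$|(\Theta_P^Q\phi)^\natural(g)|\leq\nu(\phi)\<H_Q(g)\>^{-k}.$$
For $\alpha\in\Delta^Q$, we combine Prop.\ \ref{prop:asym}, hypothesis (B) and the theorem for $R_\alpha$. This gives
$$|(\Theta_P^Q\phi)^\natural(g)|\leq\nu(\phi)\<\alpha(H_0(g))\>^{-k}.$$
As $|H_0(g)|\ll|H_Q(g)|+\sum_{\alpha\in\Delta^Q}|\alpha(H_0(g))|$, we get \eqref{eq:loc} for $x=0$. Applying this to $T_x\phi$, we find for each $k$ an $N_k$ with
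\begin{equation}\label{eq:crude}
|(\Theta_P^QT_x\phi)^\natural(g)|\leq\nu(\phi)\,\<x\>^{N_k}\<H_0(g)\>^{-k}.
\end{equation}

\medskip\noindent{\it Step 2: Reductions.} For $x\in\a_Q$ we have $(\Theta^Q_PT_x\phi)^\natural(g)=(\Theta^Q_P\phi)^\natural(\exp(-x)g)$. So we may assume $x\in\a_P^Q$. By \eqref{eq:L1}, $\Theta^Q_PT_x\phi=\Theta^Q_{P'}T_{wx}S_w\phi$ for $w\in W^Q(P,P')$. So, using (B), we may assume $x=[x]_Q$. By \eqref{eq:crude} we may also assume that $|x|$ is large.

Choose $\alpha\in\Delta^Q$ with $\alpha(x)$ maximal, so that $\alpha(x)\gg|x|$, and put $R=R_\alpha$. Since $x\in\a_P$, we have $P\subseteq R$. Write $x=\sum_{\beta\in\Delta^Q}\beta(x)Y_\beta$ and let $w\in W^Q\setminus W^R$. All $Y_\beta$ are dominant, so $Y_\alpha\cdot(Y_\beta-wY_\beta)\geq0$. The inequality is strict for $\beta=\alpha$, because $wY_\alpha\neq Y_\alpha$. As $W^R$ fixes $Y_\alpha$, we get
$$Y_\alpha\cdot(x-[wx]_R)=Y_\alpha\cdot(x-wx)\gg|x|.$$
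Hence there is an $\varepsilon>0$, depending only on $G$, such that
\begin{equation}\label{eq:sep}
|x-wx|\geq3\varepsilon|x|\quad\text{and}\quad|x-[wx]_R|\geq3\varepsilon|x|\qquad\text{for all }w\in W^Q\setminus W^R,
\end{equation}
and such that $\alpha(y)\geq\varepsilon|x|$ whenever $|y-x|\leq2\varepsilon|x|$. Put
$$f=\Theta_P^QT_x\phi,\qquad f_1=\Theta_P^RT_x\phi.$$
We write $O(|x|^{-\infty})$ for a quantity which, for every $k$, is bounded by $\nu(\phi)|x|^{-k}$ for some $\nu$. If the quantity is quadratic in $\phi$, then $\nu(\phi)$ is replaced by its square.

\medskip\noindent{\it Step 3: Points close to $x$.} Let $g\in\Sie^Q$ with $|H_0(g)-x|\leq2\varepsilon|x|$. By Prop.\ \ref{prop:asym},
$$f^\natural(g)=\sum_{(P',w)\in\mathcal W}(\Theta^R_{P'}T_{wx}S_w\phi)^\natural(g)+O(|x|^{-\infty}).$$
The term with $w=1$ is $f_1^\natural(g)$. In all other terms $w\notin W^R$. They are $O(|x|^{-\infty})$ by (B), \eqref{eq:sep} and the theorem for $R$. Thus
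\begin{equation}\label{eq:near}
f^\natural(g)=f_1^\natural(g)+O(|x|^{-\infty}).
\end{equation}
As $[x]_R=x$, the theorem for $R$ now gives \eqref{eq:loc} for these $g$.

\medskip\noindent{\it Step 4: Exhaustion of the mass.} By \eqref{eq:L1} and \eqref{eq:sep},
\begin{equation}\label{eq:norms}
\|f\|^2_{L^2(X_Q)}-\|f_1\|^2_{L^2(X_R)}=\sum_{w\in W^Q(P,P)\setminus W^R}(T_{wx}S_w\phi,T_x\phi)=O(|x|^{-\infty}),
\end{equation}
because $\phi$ and $S_w\phi$ are Schwartz functions.

Let $Z$ be the ball of radius $\varepsilon|x|$ around $x$. As $\alpha$ is large on $Z$, we have $\Sie^Q(Z)=\Sie^R(Z)$. Let $\tilde X$ be the image of this set in $A_G^\R R(F)N_Q(\A)\backslash G(\A)$. By (R1), $\tilde X$ maps bijectively onto $X_Q(Z)$. It is also the full preimage of $X_R(Z)$, and the fibres over $X_R$ have volume one. Therefore
$$\|f\|_{L^2(X_Q(Z))}=\|f\|_{L^2(\tilde X)},\qquad\|f_1\|_{L^2(X_R(Z))}=\|f_1\|_{L^2(\tilde X)}.$$
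By \eqref{eq:near} and (R2), these two numbers differ by $O(|x|^{-\infty})$. By (R2) and the theorem for $R$, the norm of $f_1$ on the complement of $X_R(Z)$ is $O(|x|^{-\infty})$. Comparing with \eqref{eq:norms}, we conclude that
\begin{equation}\label{eq:mass}
\int_{X_Q\setminus X_Q(Z)}|f|^2=O(|x|^{-\infty}).
\end{equation}

\medskip\noindent{\it Step 5: Points far from $x$.} Let $g\in\Sie^Q$ with $|H_0(g)-x|>2\varepsilon|x|$. By (R1), $g\omega$ does not meet $X_Q(Z)$. Apply \eqref{eq:mass} with $\calD^j\phi$ in place of $\phi$, and use (R3). This shows that $f^\natural(g)=O(|x|^{-\infty})$, uniformly in $g$. Taking the geometric mean with \eqref{eq:crude}, we get for every $k$
$$|f^\natural(g)|\leq\nu(\phi)\<x\>^{-k}\<H_0(g)\>^{-k}\leq\nu(\phi)\<H_0(g)-x\>^{-k}.\qedhere$$
\end{proof}

\section{Exponents and intertwining operators of classical groups}\label{sect:classical}

In this section $G$ is a quasi-split symplectic, special orthogonal or unitary group. In the unitary case $E/F$ is the underlying quadratic extension, and otherwise $E=F$. Every $L_P$ is a product of groups $\GL_m$ over $E$ and one group $G_-$ of the same type as $G$. We may assume that $K=\prod_vK_v$. Let $S$ be a sufficiently large finite set of places, so that outside $S$ all data are unramified and $K_v$ is the standard hyperspecial subgroup.

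\subsection{Input from the endoscopic classification}
Let $\sigma\subseteq L^2_{dis}([L_P])$ be irreducible, and assume that it contributes to $\calH_P$. We use the following results. For even orthogonal groups they hold up to the outer automorphism, which does not affect our arguments.

\begin{enumerate}
\item[(E1)] The representation $\sigma$ has an Arthur parameter $\psi$. On each factor of $L_P$, it is a formal sum of terms $\tau\boxtimes[b]$. Here $\tau$ is a cuspidal representation of some $\GL_m(\A_E)$, trivial on $A^\R_{\GL_m}$, and $[b]$ is the irreducible representation of ${\rm SL}_2(\C)$ of dimension $b$. For all $v$, $\sigma_v$ lies in the packet $\Pi_{\psi_v}$. See \cite{MW89}, \cite{Ar13}, Thm.\ 1.5.2, and \cite{Mok}, Thm.\ 2.5.2.

\item[(E2)] By the definition of $\Pi_{\psi_v}$, the representation $\sigma_v$ is a constituent of a representation induced from
$$u_1|\det|^{e_1}\otimes\cdots\otimes u_l|\det|^{e_l}\otimes\sigma'.$$
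The $u_i$ are unitary Speh representations, the $e_i$ are real, and $\sigma'\in\Pi_{\psi'}$ for a parameter $\psi'$ which is bounded on the Weil group. The factor $\sigma'$ is absent if $G$ is unitary and $v$ splits. By \cite{LRS} and \cite{MS}, \S3, there is an $\eta>0$, depending only on $G$, with $|e_i|\leq\frac12-\eta$.

\item[(E3)] Packets respect infinitesimal parameters, cf.\ \cite{Ar13}, \S2.2, \cite{Moe09}, \S4, and \cite{Moe14}. If $v$ is archimedean, $\sigma_v$ and $\sigma'$ have the infinitesimal characters of $\psi_v$ and $\psi'$. If $v$ is finite, the exponents in the supercuspidal support of $\sigma'$ lie in $\frac12\Z$, and the restriction of $\psi_v$ to inertia is determined by the Bernstein component of $\sigma_v$.

\item[(E4)] Normalize the standard local intertwining operators by dividing by Langlands's factor $L(0)\epsilon(0)^{-1}L(1)^{-1}$, formed with the Langlands parameter attached to the Arthur parameter. For bounded parameters, the normalized operators satisfy the cocycle relation. They are unitary, hence holomorphic, on the imaginary axis. See \cite{Ar13}, Prop.\ 2.3.1, and \cite{Mok}, Prop.\ 3.3.1.
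\end{enumerate}

For $v\notin S$, the parameter $\psi_v$ is unramified and gives the Satake parameter of $\sigma_v$, cf.\ \cite{Tai}, Lem.\ 4.1.1. We recall the reason, which applies to unitary groups as well. By (E2) it suffices to treat $\psi'$. The character identity for the element $s_{\psi'}$ expresses the sum of the characters in $\Pi_{\psi'}$, without signs, as an endoscopic transfer. This sum does not vanish on the unit of the spherical Hecke algebra. The ordinary and the twisted fundamental lemma then show that the corresponding representations of general linear groups are unramified.

Only finitely many Bernstein components have $K_v$-fixed vectors. So (E3) shows that the representations $\tau$ in (E1) have bounded conductor. If $V_{\sigma,\kappa}\neq0$ has eigenvalue $\Lambda$, then their archimedean parameters are bounded by a polynomial in $\Lambda$.

\begin{prop}\label{prop:A}
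Hypothesis {\rm (A)} holds.
\end{prop}

\begin{proof}
Let $\mu$ be a cuspidal exponent of $\varphi\in V_{\sigma,\kappa}$ along $P'$. There is a unitary cuspidal representation $\pi$ of $L_{P'}(\A)$ such that, at almost all places, $\sigma_v$ is a constituent of the representation induced from $\pi_v\otimes e^{\re\mu}$. Apply (E1) to $\sigma$ and to $\pi$, and compare the resulting isobaric sums by the theorem of Jacquet and Shalika \cite{JS}. It follows that the coordinates of $\re\mu$ with respect to the characters $|\det|_E$ lie in $\frac12\Z$.

Hence the values of $\re\mu$ on the fundamental coweights in $\a_{P'}^P$ lie in a fixed discrete subgroup of $\R$. They are negative by \cite{MW95}, I.4.11, so they are bounded away from $0$. Every exponent of $\varphi$ is the restriction of a cuspidal exponent, and (A) follows.
\end{proof}

\subsection{Factorization of the intertwining operators}
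Every $M(w,\lambda)$ is a product of operators attached to elementary symmetries, cf.\ \cite{MW95}, I.1.8 and IV.4.1. So let $w$ be elementary. It corresponds to an inclusion $\GL_m\times\GL_{m'}\subset\GL_{m+m'}$, or to an inclusion of $\GL_m\times G_-$ into a classical group. Let $s$ be the difference of the two relevant coordinates of $\lambda$ in the first case, and the $\GL_m$-coordinate in the second.

Up to an isometry independent of $\lambda$ and a fixed unitary character of $i\check\a_P$, the operator $M(w,\lambda)$ is given on $V_{\sigma,\kappa}$ by
\begin{equation}\label{eq:fact}
r(s)\bigotimes_{v\in S}R_v(s).
\end{equation}
Here $R_v(s)$ is the local operator normalized by $\psi_v$ as in (E4), and $r(s)$ is the product of all local normalizing factors. We always restrict $R_v(s)$ to the $K_v$-fixed vectors if $v$ is finite, and to the given type if $v$ is archimedean.

Put $B=2\Lambda+|\im s|$. We call a family of meromorphic functions of $s$, indexed by the pairs $(\sigma,\kappa)$, {\it tame}, if there is an $N$ such that its members are holomorphic and of norm at most $B^N$ for $|\re s|\leq B^{-N}$. A product of boundedly many tame families is tame.

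\subsection{The global factor}

\begin{lem}\label{lem:global}
The family $r(s)$ is tame.
\end{lem}

\begin{proof}
Decompose the tensor products and the symmetric and exterior squares of the representations $[b]$ by the Clebsch--Gordan formula. The quotient of $L$-functions belonging to each irreducible summand $[c]$ telescopes. Hence, up to $\epsilon$-factors, $r(s)$ is a product of boundedly many quotients
$$\frac{L(z+1-a)}{L(z+a)},\qquad z\in\{s,2s\},\quad a=\frac{c+1}2\geq1.$$
Here $L=L_\infty L_f$ is a completed Rankin--Selberg, symmetric square, exterior square or Asai $L$-function of representations $\tau$ as in (E1). For the agreement of the local factors see \cite{He}.

The function $z(z-1)L(z)$ is entire of finite order, and $L$ satisfies the usual functional equation and does not vanish at $1$. See \cite{MW89}, Appendice, \cite{Sh}, \cite{GS}, \cite{Gr} and \cite{GrS}. The conductors are bounded, so all $\epsilon$-factors and their inverses are tame. By the functional equation, it remains to show that
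$$\overline{L(a-\bar z)}\big/L(a+z)$$
is tame.

The factor $L_\infty(z)$ is a product of boundedly many functions $\Gamma_\R(z+\beta)$, where $|\beta|\leq B^{O(1)}$ and $\re\beta\geq-1+2\eta$. Its logarithmic derivative at $a+z$ is $O(\log B)$ for $|\re z|\leq\eta$. So the archimedean part of the quotient is tame.

Let $e\in\{0,1\}$ be the order of the pole of $L$ at $1$, and put $L^*(z)=(z-1)^eL_f(z)$. The functional equation and the Phragm\'en--Lindel\"of principle give $|L^*|\leq B^{O(1)}$ in fixed vertical strips. The same then holds for its derivative. It is therefore enough to prove that
\begin{equation}\label{eq:lower}
|L^*(z)|\geq B^{-O(1)}\qquad\text{for }\re z=a.
\end{equation}

First let $L$ be a Rankin--Selberg $L$-function. For $a=1$, \eqref{eq:lower} follows from Brumley's lower bounds for the values on this line and for the residue. They are polynomial in the analytic conductor, see \cite{Br} and the appendix to \cite{La13}. For $a\geq\frac32$, note that $\log L_f$ is holomorphic for $\re z>1$ and bounded for $\re z\geq3$. Its real part is at most $O(\log B)$ for $\re z\geq\frac98$. So \eqref{eq:lower} follows from the Borel--Carath\'eodory inequality.

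In the remaining cases there is a second function $L_1$ of the same kind such that $LL_1$ is a Rankin--Selberg $L$-function. As neither vanishes at $1$, we have $(LL_1)^*=L^*L_1^*$. The lower bound for this product and the upper bound for $L_1^*$ give \eqref{eq:lower}.
\end{proof}

\subsection{The local operators}

\begin{lem}\label{lem:holo}
For every $v$, the operator $R_v(s)$ is holomorphic for $|\re s|<\eta$ and unitary for $\re s=0$.
\end{lem}

\begin{proof}
Standard operators and their normalizing factors are multiplicative. So, by (E2), $R_v(s)$ is the operator induced on a subquotient by a product of normalized operators of two kinds. They are attached to
\begin{enumerate}
\item[(i)] $u|\det|^z\times u'$ on a general linear group, where $z=js\pm e_i\pm e_{i'}$ and $j\in\{1,2\}$;
\item[(ii)] $u|\det|^z\rtimes\sigma'$ on a classical group, where $z=s\pm e_i$.
\end{enumerate}
Here $u$ and $u'$ are unitary Speh representations. It suffices to prove holomorphy for $|\re z|<1$ in case (i), and for $|\re z|<\frac12$ in case (ii).

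Ad (i): This goes back to \cite{MW89}, Part I, and we recall a proof. Let $|\re z_0|<1$. The complementary series $u|\det|^y\times u|\det|^{-y}$, $|y|<\frac12$, are irreducible and unitary, and so are their products, cf.\ \cite{Tad}, \cite{Vo}. Taking $y=\re z_0/2$, we see that $u|\det|^{z_0}\times u'$ is irreducible.

Let $I(z)$ be the product of the essentially square-integrable factors in the Langlands data of $u|\det|^z$ and $u'$, arranged so that the exponents decrease weakly at $z_0$. Realize $u$ and $u'$ as the images of their long intertwining operators. The normalized operators for the appropriate permutations then give maps
$$A(z):I(z)\ra u|\det|^z\times u',\qquad A'(z):I(z)\ra u'\times u|\det|^z.$$
They are holomorphic at $z_0$, since the exponents lie in the closed positive chamber. Moreover, $A(z_0)$ is non-zero, being a factor of the long operator of $I(z_0)$. Hence it is surjective, and on each finite-dimensional isotypic component $A(z)$ has a holomorphic right inverse near $z_0$. Our operator $R(z)$ satisfies $R(z)A(z)=A'(z)$, so it is holomorphic at $z_0$.

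Ad (ii): By (E4) there is no pole with $\re z=0$. So it is enough to show that all poles have $\re z\in\frac12\Z$. The $L$-factors in the normalizing factor are shifts of $L(z,u\times\psi')$ and of a symmetric square, exterior square or Asai factor of $u$ at $2z$. As the parameters are bounded and $u$ is a single Speh representation, their poles have $\re z\in\frac12\Z$.

It remains to consider the standard operator. Let $v$ be finite. Embed $u\otimes\sigma'$ in a representation induced from supercuspidal data, with exponents $a_i$ for $u$ and $a'_j$ for $\sigma'$. By (E3), all $a_i$ and $a'_j$ lie in $\frac12\Z$. Moreover, $a_i+a_{i'}\in\Z$. The operator factors into corank one operators for supercuspidal data, with arguments $z+a_i$, $z+a_i\pm a'_j$ and $2z+a_i+a_{i'}$. Such an operator can have a pole only if its argument is purely imaginary, cf.\ \cite{Wa}, IV.1. This forces $\re z\in\frac12\Z$.

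If $v$ is archimedean, we embed $u\otimes\sigma'$ in a principal series. A rank one factor can have a pole only if the infinitesimal character is integral on one of its coroots. By (E3), the real parts of the coordinates of the infinitesimal characters of $u$ and $\sigma'$ satisfy the same conditions as $a_i$ and $a'_j$. So again $\re z\in\frac12\Z$.

Finally, the cocycle relation for the factors shows that the inverse of $R_v(s)$ is the normalized operator in the opposite direction. For $\re s=0$ the latter is the adjoint of $R_v(s)$, up to a scalar of absolute value one. This is because $\sigma_v$ is unitary and the contragredient of $\psi_v$ is its complex conjugate. Hence $R_v(s)$ is unitary there.
\end{proof}

\begin{lem}\label{lem:local}
For every $v\in S$, the family $R_v(s)$ is tame.
\end{lem}

\begin{proof}
Fix $t\in\R$ and put $B=2\Lambda+|t|$. Let $U$ be the disc of radius $\eta$ around $it$, and $U'$ the concentric disc of radius $\eta/2$. Put $\zeta=q_v^{-s}$ if $v$ is finite, and $\zeta=s$ otherwise. We claim that on $U$
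\begin{equation}\label{eq:shape}
R_v(s)=e^{h(s)}A(\zeta)/b(\zeta),
\end{equation}
where $A$ is an operator-valued and $b$ a scalar polynomial, both of degree at most $n=B^{O(1)}$, and $h$ is holomorphic with $h(it)=0$ and $|h'|\leq n$.

Let $v$ be finite. The standard operator is the restriction of an operator for supercuspidal data. These data lie in finitely many inertial classes, and on each class the operator is a rational function, cf.\ \cite{Wa}, IV.1.1. The normalizing factors are rational of bounded degree, since the conductors are bounded. So the claim holds with $h=0$ and bounded $n$.

Let $v$ be archimedean. If we normalize by the Langlands parameter of $\sigma_v$, then on the type $\kappa$ the operator is a quotient of a polynomial by a scalar polynomial, both of degree $O(1+\|\kappa\|)$. See Lapid's appendix to \cite{MS}. The two normalizations differ by an exponential and by boundedly many factors $\Gamma(cs+\beta)^{\pm1}$, where $c$ lies in a fixed finite set and $|\beta|\leq B^{O(1)}$. We move the boundedly many zeros and poles of these factors within distance $1$ of $U$ into $A$ and $b$. What remains has logarithmic derivative $B^{O(1)}$ on $U$. This proves \eqref{eq:shape}.

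By Lem.\ \ref{lem:holo}, after cancelling common factors, $b$ has no zero on $\zeta(U)$. Normalize it to take the value $1$ at $s=it$. Then $|b|^{\pm1}\leq e^{O(n)}$ on $U'$. As $R_v$ is unitary on the imaginary axis, $\|A\|\leq e^{O(n)}$ on the vertical diameter of $U'$. The Bernstein--Walsh inequality for polynomials of degree $n$ extends this bound to $U'$.

So the subharmonic function $\log\|R_v\|$ is at most $O(n)$ on $U'$, and it vanishes on the vertical diameter. The two-constants theorem on each half-disc gives
$$\log\|R_v(y+it)\|\leq O(n|y|),\qquad -\eta/4\leq y\leq\eta/4.$$
Hence $R_v(y+it)$ is bounded for $|y|\leq\eta/(4n)$.
\end{proof}

\begin{prop}\label{prop:B}
Hypothesis {\rm (B)} holds.
\end{prop}

\begin{proof}
We may assume that $w$ is elementary. By Lem.\ \ref{lem:global} and Lem.\ \ref{lem:local}, the family \eqref{eq:fact} is tame. By Cauchy's formula, every derivative of $M(w,\lambda)|_{V_{\sigma,\kappa}}$ on $i\check\a_P$ is bounded by a polynomial in $\Lambda+|\lambda|$, which does not depend on $(\sigma,\kappa)$. The operator $M(w,\lambda)$ maps the spaces $V_{\sigma,\kappa}$ onto mutually orthogonal subspaces of $\calH_{P'}$. These do not depend on $\lambda$ and have the same eigenvalues $\Lambda$. Now (B) follows from Leibniz's rule.
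\end{proof}

\section{Main results: The spectral decomposition of the Schwartz space}

\subsection{General reductive groups}
Let $\calS^W$ be the closed subspace of $\bigoplus_P\calS_P$ defined by the equations $\phi_{P'}=S_w\phi_P$, $w\in W(P,P')$. For $f\in L^2([G])$ put $\calF f=(\Theta_P^*f)_P$.

\begin{thm}\label{thm:general}
Let $G$ be a connected reductive group over $F$ which satisfies {\rm (A)}. Then the following assertions are equivalent:
\begin{enumerate}
\item Hypothesis {\rm (B)} holds.
\item For every $P$, the operators $\Theta_P$ and $\Theta_P^*$ restrict to continuous maps $\calS_P\ra\calC([G])^K$ and $\calC([G])^K\ra\calS_P$.
\end{enumerate}
If they hold, then $\calF:\calC([G])^K\ra\calS^W$ is an isomorphism of Fr\'echet spaces, with inverse $(\phi_P)\mapsto\sum_Pn_P^{-1}\Theta_P\phi_P$.
\end{thm}

\begin{proof}
Assume (B). Apply Thm.\ \ref{thm:loc} with $Q=G$ and $x=0$ to the functions $\calD^j\phi$. By (R1) and (R2),
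$$\|\calD^j\Theta_P\phi\|_{L^2(g\omega)}\leq\nu(\phi)\<H_0(g)\>^{-k},\qquad g\in\Sie^G.$$
So (R3) shows that $\Theta_P:\calS_P\ra\calC([G])^K$ is continuous.

Next, let $f\in\calC([G])^K$ and put $\Phi=\Theta_P^*f$. Then $\|\Phi\|_d\ll\|\calD^df\|$ for all $d$. We write $p$ for continuous seminorms on $\calC([G])^K$. Thm.\ \ref{thm:loc} and (R2) give, for $\phi\in\calS_P$ and large $k$,
$$|(\Phi,T_x\phi)|=|(f,\Theta_PT_x\phi)|\leq p(f)\nu(\phi)\int_{\a_0}\<y\>^{-k}\<y-[x]_G\>^{-k}dy\ll p(f)\nu(\phi)\<x\>^{-k}.$$
Fix a non-negative $\chi\in C_c^\infty(\a_P)$ which equals $1$ on the unit ball. Define $\phi$ by $\check\phi(y)=\chi(y)\check\Phi(x+y)$. Then $\nu(\phi)\ll\|\Phi\|_d$ for some $d$, uniformly in $x$. We obtain
$$\int_{|y-x|\leq1}\|\check\Phi(y)\|^2\,dy\ll(\Phi,T_x\phi)\ll p(f)^2\<x\>^{-k}$$
for every $k$. The same holds with $\calD^df$ in place of $f$. Hence $\Theta_P^*:\calC([G])^K\ra\calS_P$ is continuous, which proves (2). The last assertion of the theorem follows from (2), \eqref{eq:L1} and \eqref{eq:L2}.

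Conversely, assume (2). By \eqref{eq:L1}, $\sum_{w\in W(P,P')}S_w$ maps $\calS_P$ to $\calS_{P'}$. Choose $x\in\a_P$ such that the vectors $wx$ are distinct, and apply this operator to $\lambda(x)^j\phi(\lambda)$. We find that
$$\lambda\mapsto\sum_w\lambda(wx)^j\,(S_w\phi)(\lambda)$$
lies in $\calS_{P'}$ for all $j\geq0$. By Cramer's rule, the product of each $S_w\phi$ with the Vandermonde determinant of the $\lambda(wx)$ lies in $\calS_{P'}$. This determinant is a product of linear forms $\lambda\mapsto\lambda(y)$ with $0\neq y\in\a_{P'}$.

If $\ell$ is such a form, $\Psi$ is square-integrable and $\ell\Psi$ is a Schwartz function, then $\ell\Psi$ vanishes on $\ker\ell$. So $\Psi$ is a Schwartz function. Dividing by the linear forms one at a time, we get $S_w\phi\in\calS_{P'}$. Continuity follows from the closed graph theorem.
\end{proof}

\begin{cor}\label{cor:bound}
Assume {\rm (A)} and {\rm (B)}. Let $\partial$ be a differential operator on $i\check\a_P$ of order $m$ with constant coefficients. There is a $d$ such that
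$$|\partial E_P(\varphi,\lambda)^\natural(g)|\ll\<H_0(g)\>^m\<\lambda\>^d\,\|\calD^d\varphi\|$$
for all $\varphi\in{\rm span}\,\calB_P$, $\lambda\in i\check\a_P$ and $g\in\Sie^G$. In particular, the unitary Eisenstein series extend by continuity to all $\varphi\in\calH_P^\infty$, with the same bounds.
\end{cor}

\begin{proof}
Fix $\chi\in C_c^\infty(i\check\a_P)$ which equals $1$ near $0$. Given $\lambda_0$, put $\phi(\lambda)=\chi(\lambda-\lambda_0)\varphi$. Then $x\mapsto(\Theta_PT_x\phi)(g)$ is the Fourier transform of $\lambda\mapsto\chi(\lambda-\lambda_0)E_P(\varphi,\lambda)(g)$. By Fourier inversion and Thm.\ \ref{thm:loc},
$$|\partial E_P(\varphi,\lambda_0)^\natural(g)|\ll\nu(\phi)\sum_{w\in W}\int_{\a_P}\<x\>^m\<H_0(g)-wx\>^{-k}dx\ll\nu(\phi)\<H_0(g)\>^m,$$
if $k$ is large. Finally, $\nu(\phi)\ll\<\lambda_0\>^d\|\calD^d\varphi\|$ for some $d$.
\end{proof}

\subsection{Classical groups}
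We now let $K$ vary, and give $\calS^W(G)=\varinjlim_K\calS^W$ its LF-topology.

\begin{thm}\label{thm:classical}
Let $G$ be a quasi-split symplectic, special orthogonal or unitary group over a number field. Then
$$\calF:\calC([G])\longrightarrow\calS^W(G)$$
is a $G(\A)$-equivariant isomorphism of LF-spaces, with inverse $(\phi_P)\mapsto\sum_Pn_P^{-1}\Theta_P\phi_P$. The bounds of Cor.\ \ref{cor:bound} hold at every level.
\end{thm}

\begin{proof}
By Prop.\ \ref{prop:A} and Prop.\ \ref{prop:B}, Thm.\ \ref{thm:general} and Cor.\ \ref{cor:bound} apply for every $K$. The resulting isomorphisms are restrictions of Langlands's isometry. So they are compatible, and their limit is $G(\A)$-equivariant. By Cor.\ \ref{cor:bound}, the integral defining $\Theta_P\phi$ converges absolutely for every $\phi\in\calS_P$.
\end{proof}

\begin{rem}
For an associate class $\{P\}$, the operator $\sum_{P'\in\{P\}}n_{P'}^{-1}\Theta_{P'}\Theta_{P'}^*$ is the orthogonal projection onto the part $L^2_{\{P\}}$ of $L^2([G])$ which is built from the discrete spectrum of $L_P$. For the groups of Thm.\ \ref{thm:classical} it is continuous on $\calC([G])$. We therefore get a locally convex direct sum of $G(\A)$-representations
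$$\calC([G])=\bigoplus_{\{P\}}\ \calC([G])\cap L^2_{\{P\}}.$$
Dually, every continuous linear form on $\calC([G])$ has a unique spectral expansion, given by a continuous linear form on $\calS^W(G)$. This applies to every period integral which extends continuously to $\calC([G])$.
\end{rem}

\begin{thebibliography}{AGIKMS}

\bibitem[Ar05]{Ar05} J. Arthur, {\it An introduction to the trace formula}, Clay Math. Proc. {\bf 4} (2005), 1--263.

\bibitem[Ar13]{Ar13} J. Arthur, {\it The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. {\bf 61}, 2013.

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, {\it Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

\bibitem[Be]{Be} J. Bernstein, {\it On the support of Plancherel measure}, J. Geom. Phys. {\bf 5} (1988), 663--710.

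\bibitem[BL]{BL} J. Bernstein, E. Lapid, {\it On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. {\bf 37} (2024), 187--234.

\bibitem[Bo]{Bo} P. Boisseau, {\it The fine spectral expansion of the Rankin--Selberg period}, arXiv:2601.02542.

\bibitem[Br]{Br} F. Brumley, {\it Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. {\bf 128} (2006), 1455--1474.

\bibitem[Ch]{Ch} P.-H. Chaudouard, {\it A spectral expansion for the symmetric space $\GL_n(E)/\GL_n(F)$}, arXiv:2204.06069.

\bibitem[De]{De} P. Delorme, {\it On the spectral theorem of Langlands}, arXiv:2006.12893.

\bibitem[DHS]{DHS} P. Delorme, P. Harinck, Y. Sakellaridis, {\it Paley--Wiener theorems for a $p$-adic spherical variety}, Mem. Amer. Math. Soc. {\bf 269} (2021), no.\ 1312.

\bibitem[FL]{FL} T. Finis, E. Lapid, {\it On the analytic properties of intertwining operators I: global normalizing factors}, Bull. Iranian Math. Soc. {\bf 43} (2017), 235--277.

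\bibitem[Fr]{Fr} J. Franke, {\it Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 31} (1998), 181--279.

\bibitem[GS]{GS} S. Gelbart, F. Shahidi, {\it Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. {\bf 14} (2001), 79--107.

\bibitem[Gr]{Gr} N. Grbac, {\it On the residual spectrum of split classical groups supported in the Siegel maximal parabolic subgroup}, Monatsh. Math. {\bf 163} (2011), 301--314.

\bibitem[GrS]{GrS} N. Grbac, F. Shahidi, {\it Endoscopic transfer for unitary groups and holomorphy of Asai $L$-functions}, Pacific J. Math. {\bf 276} (2015), 185--211.

\bibitem[G\v Z]{GZ} H. Grobner, S. \v Zunar, {\it On the notion of the parabolic and the cuspidal support of smooth-automorphic forms and smooth-automorphic representations}, arXiv preprint (2021).

\bibitem[HD]{HD} C. Halleck-Dub\'e, {\it The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

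\bibitem[He]{He} G. Henniart, {\it Correspondance de Langlands et fonctions $L$ des carr\'es ext\'erieur et sym\'etrique}, Int. Math. Res. Not. (2010), 633--673.

\bibitem[JS]{JS} H. Jacquet, J. Shalika, {\it On Euler products and the classification of automorphic forms II}, Amer. J. Math. {\bf 103} (1981), 777--815.

\bibitem[La11]{La11} E. Lapid, {\it On Arthur's asymptotic inner product formula of truncated Eisenstein series}, Clay Math. Proc. {\bf 13} (2011), 309--331.

\bibitem[La13]{La13} E. Lapid, {\it On the Harish-Chandra Schwartz space of $G(F)\backslash G(\A)$}, with an appendix by F. Brumley, in: Automorphic representations and $L$-functions, Tata Inst. Fundam. Res. Stud. Math. {\bf 22} (2013), 335--377.

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick, P. Sarnak, {\it On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. {\bf 66}, Part 2 (1999), 301--310.

\bibitem[M\oe09]{Moe09} C. M\oe glin, {\it Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory {\bf 19} (2009), 797--840.

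\bibitem[M\oe14]{Moe14} C. M\oe glin, {\it Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. {\bf 614} (2014), 295--336.

\bibitem[MW89]{MW89} C. M\oe glin, J.-L. Waldspurger, {\it Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 22} (1989), 605--674.

\bibitem[MW95]{MW95} C. M\oe glin, J.-L. Waldspurger, {\it Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. {\bf 113}, 1995.

\bibitem[Mok]{Mok} C. P. Mok, {\it Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. {\bf 235} (2015), no.\ 1108.

\bibitem[MS]{MS} W. M\"uller, B. Speh, {\it Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, with an appendix by E. Lapid, Geom. Funct. Anal. {\bf 14} (2004), 58--93.

\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, {\it Periods and harmonic analysis on spherical varieties}, Ast\'erisque {\bf 396} (2017).

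\bibitem[Sh]{Sh} F. Shahidi, {\it Eisenstein series and automorphic $L$-functions}, AMS Colloq. Publ. {\bf 58}, 2010.

\bibitem[Tad]{Tad} M. Tadi\'c, {\it Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 19} (1986), 335--382.

\bibitem[Ta\"i]{Tai} O. Ta\"ibi, {\it Dimensions of spaces of level one automorphic forms for split classical groups using the trace formula}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 50} (2017), 269--344.

\bibitem[Vo]{Vo} D. Vogan, {\it The unitary dual of $\GL(n)$ over an Archimedean field}, Invent. Math. {\bf 83} (1986), 449--505.

\bibitem[Wa]{Wa} J.-L. Waldspurger, {\it La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu {\bf 2} (2003), 235--333.

\end{thebibliography}

\end{document}
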